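\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Gs}{\mathsf G}
\newcommand{\Ls}{\mathsf L}
\newcommand{\Ps}{\mathsf P}
\newcommand{\Qs}{\mathsf Q}
\newcommand{\expo}{\mathsf e}
\newcommand{\conn}{\leftrightarrow}
\DeclareMathOperator{\jsc}{sc}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dn}{dn}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The $Z$-invariant Potts model on isoradial graphs:\\ local formula and Wulff crystal}
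\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random-cluster and Potts models with $q>4$ at their transition point, on an arbitrary isoradial graph with bounded angles. We prove a local formula for the two-point function of the free measure: it is a superposition of products of discrete massive exponential functions, against measures which depend on $q$ only. We deduce the exact rate of decay in every direction. It is twice that of the $Z$-invariant massive Green function, for an explicit elliptic modulus $k=k(q)$. In particular, the phase transition is of first order on all these graphs. When the graph is periodic, the Wulff crystal is bounded by the oval of a Harnack curve of genus~$1$. For the square lattice it is the set $\cosh(p_1/2)+\cosh(p_2/2)\le\sqrt{k'}+1/\sqrt{k'}$.
\end{abstract}

\section{Introduction}

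Let $\Gs$ be an infinite isoradial graph. Its diamond graph $\Gs^\diamond$ is a tiling of the plane by unit rhombi, one for each edge $e$ of $\Gs$. We denote by $\overline\theta_e$ the half-angle of this rhombus at the endpoints of $e$, and assume throughout that $\overline\theta_e\in(\varepsilon,\frac\pi2-\varepsilon)$ for some $\varepsilon>0$. Fix a real number $q>4$ and write $\sqrt q=2\cosh\lambda$ with $\lambda>0$. The \emph{$Z$-invariant random-cluster model} gives a set $\omega$ of open edges the weight
\begin{equation}\label{eq:weights}
q^{\#\text{clusters}}\prod_{e\in\omega}\sqrt q\,\frac{\sinh u_e}{\sinh(\lambda-u_e)},\qquad u_e=\frac{2\lambda}{\pi}\overline\theta_e .
\end{equation}
Let $\phi^0_\Gs$ and $\phi^1_\Gs$ be the free and wired infinite volume measures. For integer $q$, the probability $\phi^0_\Gs(x\conn y)$ that $x$ and $y$ are connected is the normalized spin correlation of the $q$-state Potts model at its transition point, in the disordered phase.

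Define the elliptic modulus $k\in(0,1)$, with complement $k'=\sqrt{1-k^2}$ and quarter periods $K,K'$, by
\begin{equation}\label{eq:modulus}
K/K'=2\lambda/\pi .
\end{equation}
Let $e^{i\overline\alpha_1},\dots,e^{i\overline\alpha_m}$ be the steps of a path of $\Gs^\diamond$ from $x$ to $y$, and $\alpha_j=\frac{2K}{\pi}\overline\alpha_j$. The \emph{discrete massive exponential function} of Boutillier, de Tili\`ere and Raschel \cite{BdTR} is
\[
\expo_{(x,y)}(u)=\prod_{j=1}^m i\sqrt{k'}\,\jsc\Bigl(\frac{u-\alpha_j}{2}\Bigm|k\Bigr).
\]
Let $\frac{\pi}{2K}v_{x,y}$ be the argument of $y-x$. These authors show that the Green function $G^{m(k)}(x,y)$ of their massive Laplacian equals $\frac{k'}{4\pi}\int_0^{4K'}\expo_{(x,y)}(v_{x,y}+it)\,dt$. Our first result is that the same function governs the Potts model, although this model is neither Gaussian nor determinantal.

\begin{thm}\label{thm:local}
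There are positive measures $\mu_n$ on $(\RR/4K'\ZZ)^n$, $n=2,4,6,\dots$, depending only on $q$ and of total mass at most $1$, such that for every graph $\Gs$ as above and all vertices $x\neq y$,
\begin{equation}\label{eq:local}
\phi^0_\Gs(x\conn y)=\sum_{n=2,4,\dots}\int\prod_{l=1}^n\expo_{(x,y)}(v_{x,y}+it_l)\ \mu_n(dt_1,\dots,dt_n).
\end{equation}
\end{thm}

Let us comment on this formula.
\begin{itemize}
\item The right-hand side only involves the steps of a path from $x$ to $y$. The rest of the graph plays no role, and need not be periodic. Theorem~\ref{thm:lens} extends this locality to other events.
\item The term of index $n$ describes $n$ particles, each of which solves the massive Laplace equation of \cite{BdTR}. The leading term has $n=2$, as one expects from the two sides of a long cluster.
\item We do not compute the measures $\mu_n$. Their positivity and their independence of the geometry are enough to find the rate of decay, but we do not identify the subexponential correction.
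\end{itemize}

\paragraph{Context.}
Baxter \cite{Bax78} argued that correlations of $Z$-invariant models depend only on the train-tracks passing between the observed points. His argument assumes that tracks pushed far away have no influence. This is a delicate assumption at a first order transition, where boundary conditions are felt at any distance. For Laplacians, dimers and the Ising model, locality follows from explicit inverses of linear operators \cite{Ken02,BdT,BdTR}. No such operator is available for $q>4$.

Beffara, Duminil-Copin and Smirnov \cite{BDS} showed that the weights \eqref{eq:weights} are critical. On $\ZZ^2$, Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion \cite{DGHMT} proved that the transition is discontinuous, and computed the rate of decay in the diagonal direction; see \cite{RS} for another proof of discontinuity, and \cite{FK26} for Baxter's formulas for the order parameters. Duminil-Copin, Li and Manolescu \cite{DLM} transferred exponential decay, without its rate, to periodic isoradial graphs. To our knowledge, the rate had not been rigorously determined in any other direction, even on $\ZZ^2$.

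\paragraph{Exponential decay.}
The function $\expo_{(x,y)}$ is positive on $\RR+2iK'$. Set
\[
\tau(x,y)=-\min_{v\in\RR}\log\expo_{(x,y)}(v+2iK').
\]

\begin{thm}\label{thm:decay}
We have $\tau(x,y)\ge c|x-y|$ and
\[
e^{-2\tau(x,y)-o(|x-y|)}\le\phi^0_\Gs(x\conn y)\le e^{-2\tau(x,y)},
\]
where $c>0$ and the error term depend only on $q$ and $\varepsilon$. Consequently,
\[
\phi^0_\Gs(x\conn y)=G^{m(k)}(x,y)^{2+o(1)}\qquad\text{as }|x-y|\to\infty .
\]
Almost surely there is an infinite cluster under $\phi^1_\Gs$, and none under $\phi^0_\Gs$.
\end{thm}

\paragraph{Periodic graphs, Wulff crystal and Harnack curves.}
Assume now that $\Gs$ is $\ZZ^2$-periodic. For $\mathbf r\in\ZZ^2$, the inverse correlation length is $\xi^{-1}(\mathbf r)=-\lim_j\frac1j\log\phi^0_\Gs(x\conn x+j\mathbf r)$. The \emph{Wulff crystal} is
\[
\mathcal W=\{p\in\RR^2:\ p\cdot\mathbf r\le\xi^{-1}(\mathbf r)\text{ for all }\mathbf r\in\ZZ^2\}.
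\]
By \cite[Section 5.3]{BdTR}, the spectral curve of the massive Laplacian of modulus $k$ on $\Gs$ is a Harnack curve of genus $1$. The complement of its amoeba has one bounded component, which we call $D$.

\begin{thm}\label{thm:wulff}
The Wulff crystal is $\mathcal W=2\overline D$. In particular, for the self-dual model on $\ZZ^2$,
\[
\mathcal W=\Bigl\{p:\ \cosh\frac{p_1}2+\cosh\frac{p_2}2\le\sqrt{k'}+\frac1{\sqrt{k'}}\Bigr\}.
\]
\end{thm}

For the square lattice, an exact crystal shape was predicted by Fujimoto \cite{Fuj}. The closest rigorous result is that of Manolescu and Mohanarangan \cite{MM}, who prove that the crystal becomes round as $q\downarrow4$. A link between correlation length and massive Green function was known for the Ising model \cite{BD}.

\paragraph{Outline of the paper.}
\begin{itemize}
\item \textbf{Section~\ref{sec:gen}: Generalities.} The results that we quote, an estimate on the exponential function, and a criterion for recognizing the free measure.
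\item \textbf{Section~\ref{sec:transfer}: The transfer matrix.} Limits of the eigenvalues of the six-vertex transfer matrix.
\item \textbf{Section~\ref{sec:layered}: Two-point function on layered graphs.} Construction of the measures $\mu_n$.
\item \textbf{Section~\ref{sec:local}: Two-point function on isoradial graphs.} Distant train-tracks have no influence. Proof of Theorems~\ref{thm:local} and~\ref{thm:decay}.
\item \textbf{Section~\ref{sec:periodic}: The periodic case.} Proof of Theorem~\ref{thm:wulff}.
\end{itemize}

\section{Generalities}\label{sec:gen}

\subsection{Isoradial graphs and lenses}\label{sec:geom}

We refer to \cite[Section 2.1]{BdTR} for train-tracks, minimal paths and flips (star-triangle moves).

The steps of a minimal path from $x$ to $y$ lie in a half-plane \cite[Lemma 17]{BdT}. In fact they lie in a sector of opening $\pi-2\varepsilon$. Indeed, suppose that two steps make a larger angle. Then every line parallel to the first step crosses each of the two corresponding train-tracks once: one from the side of $x$ to that of $y$, the other in the opposite way. The two tracks must therefore meet, in a rhombus with an angle less than $2\varepsilon$, which is excluded. The number $m$ of steps satisfies $|x-y|\le m\le C(\varepsilon)|x-y|$, because each track separating $x$ from $y$ meets the segment $[x,y]$.

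Choose a direction of the plane and call it upward. A path is \emph{monotone} if all its steps point strictly upward. A \emph{lens} is the region between two monotone paths with the same endpoints, one weakly to the left of the other. It comes with a tiling by unit rhombi, of arbitrary angles, and a bipartition of the vertices into primal and dual ones. The two paths may touch or coincide, so a monotone path is a lens. A \emph{tiled polygon} is a convex polygon tiled in this way. It is a lens for all but finitely many upward directions.

Exchanging two distinct consecutive steps moves a monotone path across a rhombus. Repeating this, one tiles the region between the path and its rightmost (or leftmost) rearrangement. Hence every lens can be completed into a tiled polygon. We also use two known facts.
\begin{enumerate}
\item[(G1)] Two rhombus tilings of the same simply connected polygon are related by flips \cite{Ken93}.
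\item[(G2)] A finite simply connected union of rhombi of $\Gs^\diamond$ can be completed into a tiled polygon \cite[proof of Proposition 1]{dT}.
\end{enumerate}

\subsection{Elliptic functions}\label{sec:ell}

Jacobi functions have modulus $k$ unless otherwise specified. For real $v$ and $t$, let
\[
\chi(v)=\log\frac{\dn(v/2)}{\sqrt{k'}},\qquad
C(v)=\frac{1-k'\jsc^2(v/2)}{1+k'\jsc^2(v/2)},\qquad
r(t)=\frac{1-k'\cd^2(t/2\,|\,k')}{1+k'\cd^2(t/2\,|\,k')} .
\]
The functions $\chi$ and $C$ are even, strictly decreasing on $[0,2K]$, and change sign under $v\mapsto v+2K$. Since $\chi''=-\frac{k'}2\sinh2\chi$, the function $|\chi'|$ increases on $[0,K]$; it is symmetric about $K$. Moreover $0<r(0)\le r(t)\le1$, and $r(t)-r(0)\ge ct^2$ for $|t|\le2K'$.

The identities $\jsc(a+b)\jsc(a-b)=\frac{\jsc^2a-\jsc^2b}{1-k'^2\jsc^2a\,\jsc^2b}$ and $\jsc(iy)=i\sn(y|k')$ give
\begin{equation}\label{eq:modsc}
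-\log\Bigl|\sqrt{k'}\,\jsc\Bigl(\frac{v+it}2+iK'\Bigr)\Bigr|=\artanh\bigl(r(t)C(v)\bigr).
\end{equation}
For $t=0$ this equals $\chi(v)$. Thus $\tau(x,y)=\max_v\sum_j\chi(v-\alpha_j)$.

\begin{lem}\label{lem:saddle}
Suppose that $\alpha_1,\dots,\alpha_m$ span an interval $I$ of length at most $2K-\delta$, with $\delta>0$. Then the maximum $\tau$ of $\sum_j\chi(v-\alpha_j)$ is attained at some $v_0\in I$. There is $c=c(k,\delta)>0$ such that $\tau\ge cm$ and
\[
|\expo_{(x,y)}(v_0+2iK'+it)|\le e^{-\tau-cmt^2}\qquad\text{for }|t|\le2K'.
\]
\end{lem}

\begin{proof}
Let $v_0\in I$ be any critical point of $\sum_j\chi(v-\alpha_j)$, and set $\Phi(r)=\sum_j\artanh(rC(v_0-\alpha_j))$. Let $\Delta=\min_{0\le b\le2K-\delta}(C(b)-C(b+\delta))>0$. We claim that
\begin{equation}\label{eq:Phi}
\Phi'(r)\ge m\Delta/2\qquad\text{for }0\le r<1 .
\end{equation}
We have $\Phi'(r)=\sum_jf(v_0-\alpha_j)$ with $f=C/(1-r^2C^2)$. The function $f$ has the symmetries of $C$, and decreases at least as fast as $C$ on $[0,2K]$. A term with $\alpha_j=v_0$ is at least $1\ge\Delta/2$.

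Write the other $\alpha_j$ as $v_0+a$ or $v_0-b$, with $a,b>0$. Criticality means that $\sum_a|\chi'(a)|=\sum_b|\chi'(b)|$; call this sum $A$. The corresponding terms of $\Phi'(r)$ add up to
\[
\frac1A\sum_{a,b}\bigl(|\chi'(b)|f(a)+|\chi'(a)|f(b)\bigr).
\]
Consider one pair, with $b\le a$ say. Since $a<2K-b$, we have $|\chi'(a)|\ge|\chi'(b)|$. The larger value $f(b)$ thus carries the larger weight, and the weighted mean of $f(a)$ and $f(b)$ is at least
\[
\tfrac12(f(a)+f(b))\ge\tfrac12(f(b)-f(b+\delta))\ge\Delta/2 .
\]
This proves \eqref{eq:Phi}. In particular, the critical value $\Phi(r(0))$ is at least $cm$.

Every critical point lies in $I$ or $I+2K$ modulo $4K$, because elsewhere all the $\chi'(v-\alpha_j)$ have the same sign. Critical values on $I+2K$ are negative by antiperiodicity. So the maximum is attained in $I$. The last assertion follows from \eqref{eq:modsc} and \eqref{eq:Phi}.
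\end{proof}

\subsection{The random-cluster model}

For a tiled polygon $\Qs$, let $\phi^0_\Qs$ be the free measure with weights \eqref{eq:weights} on its primal graph. We freely use the basic theory \cite{Gri}: positive association, finite energy, monotonicity of free measures in the graph, and mixing of $\phi^0$ and $\phi^1$ on periodic graphs. The dual of a free measure is the wired measure on the dual graph, again with weights \eqref{eq:weights}. We quote four further results.
\begin{enumerate}
\item[(R1)] If two tiled polygons differ by a flip, their free measures can be coupled so as to preserve the edges outside the flipped hexagon, and all connections between primal vertices other than its center. See \cite[Section 2]{DLM}.
\item[(R2)] On a periodic isoradial graph, there is almost surely an infinite cluster under $\phi^1$, and none under $\phi^0$ \cite[Theorem 1.2]{DLM}.
\item[(R3)] On a periodic planar graph, no periodic, positively associated measure has almost surely both a unique infinite cluster and a unique infinite dual cluster \cite{She}, \cite[Theorem 1.5]{DRT}.
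\item[(R4)] On $\ZZ^2$, the $\phi^0$-probability that the cluster of $0$ reaches graph distance $n$ is $k'^{\,n+o(n)}$ \cite[Theorem 1.2]{DGHMT}.
\end{enumerate}
In \cite{DGHMT} the rate is written $\lambda+2\sum_{j\ge1}\frac{(-1)^j}{j}\tanh(j\lambda)$. It equals $-\log k'$ by Jacobi's product formula, since the nome of $k'$ is $e^{-2\lambda}$.

Let $\mathcal D$ be the event that there is no infinite cluster, and $\mathcal D^*$ the event that there is no infinite dual cluster. Say that a measure is \emph{Markov} if, for every finite set $U$ of vertices, the following holds. Given the edges which do not have both ends in $U$, and on the event that all edges leaving $U$ are closed, the law inside $U$ is the free measure $\phi^0_U$. This property passes to weak limits.

\begin{lem}\label{lem:phase}
Let $\psi$ be a periodic, positively associated Markov measure with finite energy on a periodic isoradial graph. If $\psi(\mathcal D)\ge\psi(\mathcal D^*)$, then $\psi(\mathcal D)>0$ and $\psi(\,\cdot\,|\,\mathcal D)=\phi^0$.
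\end{lem}

\begin{proof}
If $\psi(\mathcal D)=0$, infinite primal and dual clusters exist almost surely. They are unique by the Burton--Keane theorem \cite{BK}, which contradicts (R3).

Take boxes $B\subset B'$, and let $U$ be the set of vertices of $B'$ not connected to the complement of $B'$. Given $U$, the law inside $U$ is $\phi^0_U$. Hence, given $B\subset U$, an increasing event $A$ depending on the edges of $B$ has probability between $\phi^0_B(A)$ and $\phi^0(A)$. When $B'$ and then $B$ exhaust the graph, the event $B\subset U$ tends to $\mathcal D$.
\end{proof}

\section{The transfer matrix}\label{sec:transfer}

In this section we describe all limits of eigenvalues of the six-vertex transfer matrix. We use the inversion relation of Stroganov \cite{Str}. It was applied to excited eigenvalues by Kl\"umper, Schadschneider and Zittartz \cite{KSZ}, under analyticity assumptions. Here these assumptions are replaced by a norm bound, based on the fusion procedure of \cite{KRS}.

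\subsection{Definition and inversion relation}

Let $\CC^2$ have basis $|+\rangle,|-\rangle$. Define $R(u)$ on $\CC^2\otimes\CC^2$ by
\[
\langle a'b'|R(u)|ab\rangle=
\begin{cases}
1&\text{if }a=b=a'=b',\\
\sinh(\lambda-u)/\sinh\lambda&\text{if }a'=b\ne a=b',\\
\sinh u/\sinh\lambda&\text{if }a=b\ne a'=b',
\end{cases}
\]
the other entries being $0$. The matrix $R(0)$ exchanges the two factors. Put $\check R(u)=R(0)R(u)$. After exchanging $+$ and $-$ in one factor, $\check R$ is the usual six-vertex solution of the Yang--Baxter equation \cite[Chapter 9]{Bax82}. With subscripts indicating tensor factors, we thus have
\begin{gather}
\check R_{ab}(u-v)R_{aj}(u)R_{bj}(v)=R_{aj}(v)R_{bj}(u)\check R_{ab}(u-v),\label{eq:YB}\\
R(u)R(-u)=\rho(u):=1-\sinh^2u/\sinh^2\lambda .\label{eq:unit}
\end{gather}
The matrix $R(u)$ is symmetric, and its transpose in one factor is $R(\lambda-u)$.

For even $N$, the transfer matrix $T(u)=\tr_aR_{aN}(u)\cdots R_{a1}(u)$ acts on $(\CC^2)^{\otimes N}$. It is $i\pi$-periodic, and $T(u)^*=T(\lambda-\bar u)$. By \eqref{eq:YB} the matrices $T(u)$ commute, so they have a common orthonormal basis of eigenvectors.

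Let $s(u)=\sqrt{k'}\,\jsc(Ku/\lambda)$. By \eqref{eq:modulus}, $s(u+i\pi)=-s(u)$. In the strip $|\Re u|\le\lambda/2$, this function is holomorphic with simple zeros on $i\pi\ZZ$. By \eqref{eq:modsc}, $|s|=1$ on the boundary of the strip, $|s|<1$ inside, and $|s|\le\sqrt{k'}$ on the imaginary axis.

\begin{lem}\label{lem:inversion}
For $|\Re u|\le\lambda/2$, we have $T(u)T(u+\lambda)=\rho(u)^N(1+Y(u))$, where $Y(u)$ has operator norm at most $3|s(u)|^N$.
\end{lem}

\begin{proof}
The function $\rho$ has no zero in this strip. Let $L_j(u)=\rho(u)^{-1}R_{aj}(u)R_{bj}(u+\lambda)$, so that
\[
1+Y(u)=\tr_{ab}L_N(u)\cdots L_1(u).
\]
Let $f=|{+}{+}\rangle+|{-}{-}\rangle$, in the factors $a,b$. By \eqref{eq:unit} and the transposition property, $L_j(u)$ fixes every vector $f\otimes\psi$. Hence $Y(u)$ is the trace of the same product over the three-dimensional quotient of $\CC^2\otimes\CC^2$ by $\CC f$. The image of $L_j(0)$ consists of vectors $f\otimes\psi$, so $Y$ vanishes to order at least $N$ at $0$.

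The matrix $M=\check R(-\lambda)$ has eigenvalues $0,2,\sqrt q,\sqrt q$ and kernel $\CC f$. It therefore defines a scalar product on the quotient. Suppose that $\Re u=-\lambda/2$, that is $\bar u=-u-\lambda$. Then $|\rho(u)|^2=\rho(u)\rho(u+\lambda)$, and by \eqref{eq:YB} and \eqref{eq:unit},
\[
L_j^*ML_j=|\rho(u)|^{-2}R_{bj}(-u)R_{aj}(-u-\lambda)\,R_{aj}(u+\lambda)R_{bj}(u)\,M=M .
\]
So each $L_j$ is unitary on the quotient, and $\|Y(u)\|\le3$. Since $Y(u)^*=Y(-\bar u)$, the same bound holds for $\Re u=\lambda/2$. We conclude by applying the maximum principle to the periodic holomorphic function $Y/s^N$.
\end{proof}

\subsection{Limits of the eigenvalues}

From now on we restrict $T(u)$ to the invariant subspace spanned by the rows $\eta\in\{\pm\}^N$ with $\sum_\ell(-1)^\ell\eta_\ell=0$. This is the sector of zero arrow flux. On it, $T(u)$ is a primitive non-negative matrix for $0<u<\lambda$. Let $\Omega_N$ be the common unit Perron--Frobenius eigenvector, and $\Lambda_0(u)$ its eigenvalue.

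Let $\mathcal S$ be the set consisting of the zero function and of the functions
\begin{equation}\label{eq:S}
u\mapsto\pm\prod_{l=1}^ns(u-z_l),\qquad n\ge0\text{ even},\quad\Re z_l=\lambda/2 .
\end{equation}
It is compact for locally uniform convergence in the strip $0<\Re u<\lambda$.

\begin{prop}\label{prop:spectrum}
For large $N$, exactly two of the eigenvalues $\Lambda(u)$, counted with multiplicity, have no zero in this strip, and $\Lambda_0$ is one of them. The ratios $\Lambda/\Lambda_0$ are uniformly bounded, and all their limits as $N\to\infty$ belong to $\mathcal S$. The limit is $\pm1$ for the two zero-free eigenvalues, and only for them.
\end{prop}

\begin{proof}
Take $N$ such that $3k'^{N/2}<1$. For real $y$ we have $\Lambda(\lambda+iy)=\overline{\Lambda(iy)}$. Lemma~\ref{lem:inversion} thus gives
\begin{equation}\label{eq:boundary}
|\Lambda(\lambda+iy)|^2=|\Lambda(iy)|^2=\rho(iy)^N\bigl(1+O(k'^{N/2})\bigr)\neq0,
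\end{equation}
uniformly in $y$ and in the eigenvalue. By the argument principle, the number $n$ of zeros of $\Lambda$ in the strip, modulo $i\pi$, is even. It is the corresponding eigenvalue of
\[
\mathcal N=-\frac1{i\pi}\int_0^{i\pi}T(u)^{-1}T'(u)\,du .
\]
Keep $N$ fixed and let $\lambda$ increase to infinity. Then $k'$ decreases, so $\mathcal N$ remains defined. It is continuous in $\lambda$ and has integer eigenvalues, so its spectrum is constant. In the limit, $T(u)$ becomes $T(0)e^{-uX}$, where the diagonal matrix $X$ counts the indices $\ell$ with $\eta_\ell\neq\eta_{\ell+1}$. Hence $\mathcal N$ tends to $X$, whose kernel has dimension two.

We return to the given $\lambda$. If $\Lambda(z)=0$ and $0<\Re z\le\lambda/2$, then $-1$ is an eigenvalue of $Y(z)$, so $|s(z)|\ge3^{-1/N}$. The zeros are symmetric under $z\mapsto\lambda-\bar z$. They therefore approach the line $\Re z=\lambda/2$, uniformly, as $N\to\infty$.

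Let $\Lambda_*$ be a zero-free eigenvalue, and $\Gamma$ the Dirichlet Green function of the strip modulo $i\pi$. For $\Re z=\lambda/2$, we have $\Gamma(u,z)=-\log|s(u-z)|$. If $z_1,\dots,z_n$ are the zeros of $\Lambda$, then \eqref{eq:boundary} and the maximum principle give
\[
\log|\Lambda(u)/\Lambda_*(u)|=-\sum_{l=1}^n\Gamma(u,z_l)+O(k'^{N/2}).
\]
For fixed $u$, each $\Gamma(u,z_l)$ is bounded below by a positive constant. As $\Lambda_0(\lambda/2)$ is the spectral radius of $T(\lambda/2)$, the eigenvalue $\Lambda_0$ is zero-free for large $N$, and we can take $\Lambda_*=\Lambda_0$.

If $n\to\infty$, the ratio tends to $0$. Otherwise, any limit is a product as in \eqref{eq:S}, times a constant of modulus $1$. This constant is real because $\Lambda(\lambda-\bar u)=\overline{\Lambda(u)}$.
\end{proof}

\section{Two-point function on layered graphs}\label{sec:layered}

Let $W=(\overline\alpha_j)_{j\in\ZZ}$ be a sequence in $(0,\pi)$ with an even period. The \emph{layered graph} $\Ls_W$ is the periodic isoradial graph whose diamond graph has vertices $(\ell,j)\in\ZZ^2$, placed as follows. The step from $(\ell-1,j)$ to $(\ell,j)$ is $1$, and the step from $(\ell,j-1)$ to $(\ell,j)$ is $e^{i\overline\alpha_j}$. A vertex is primal when $\ell+j$ is even. The horizontal translation by $1$ exchanges $\Ls_W$ and its dual.

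\begin{prop}\label{prop:layered}
There are positive measures $\mu_2,\mu_4,\dots$, depending only on $q$ and of total mass at most $1$, such that for every $W$ and every even $m\ge2$, the vertices $x=(0,0)$ and $y=(0,m)$ satisfy
\[
\phi^0_{\Ls_W}(x\conn y)=\sum_n\int\prod_{l=1}^n\expo_{(x,y)}(K+it_l)\ \mu_n(dt).
\]
\end{prop}

The proof uses the Baxter--Kelland--Wu correspondence \cite{BKW}, in the probabilistic form of \cite{GP,RS}.

\begin{proof}
\textbf{Step 1: the cylinder.}
Identify $\ell$ modulo an even integer $N$, and keep the rows $|j|\le J$, with free boundary conditions. In \eqref{eq:weights}, give the weight $4$ instead of $q$ to each cluster which winds around the cylinder. The cluster weight is then $4^{\kappa}(q/4)^{\kappa_0}$, where $\kappa$ counts all clusters and $\kappa_0$ the non-winding ones.

Opening an edge lowers each of $\kappa$ and $\kappa_0$ by $0$ or $1$. It leaves $\kappa$ unchanged if and only if its ends are connected. It leaves $\kappa_0$ unchanged if and only if it closes a contractible cycle or both its ends lie in winding clusters. Both conditions are increasing. The measure thus satisfies the FKG lattice condition, and is positively associated.

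Draw the loops separating primal from dual clusters, crossing the sides of the rhombi orthogonally. A winding cluster is bounded by two non-contractible loops. By Euler's formula, the weight of a configuration is thus proportional to
\[
\sqrt q^{\;\#\text{contractible loops}}\ 2^{\#\text{other loops}}\prod_{e\text{ open}}\sinh u_e\prod_{e\text{ closed}}\sinh(\lambda-u_e).
\]
The loop weights arise by orienting each loop and giving it the weight $e^{\lambda\Theta/2\pi}$, where $\Theta$ is its total turning angle. Let the height $h$ increase by $1$ when a loop is crossed from its right to its left. To each side of a rhombus assign
\[
\eta=h(\text{primal end})-h(\text{dual end})\in\{\pm1\}.
\]

Fix $\eta$ and sum over the compatible oriented loops, rhombus by rhombus. If the four signs of a rhombus agree, it gets the weight
\[
e^{\pm u_e}\sinh(\lambda-u_e)+e^{\mp(\lambda-u_e)}\sinh u_e=\sinh\lambda .
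\]
Otherwise exactly one diagonal joins equal heights, and it must be the open one. The two arcs then turn in opposite ways, and the weight is $\sinh(\lambda\beta/\pi)$, where $\beta$ is the angle at the ends of this diagonal. Up to the factor $\sinh\lambda$, these are the entries of $R(u_j)$ with $u_j=\lambda\overline\alpha_j/\pi$, where $a,a',b,b'$ are the signs of the right, left, bottom and top sides. The two ends of the cylinder give non-negative vectors in the sector of zero flux.

Let $J\to\infty$, and call $\nu_N$ the limiting law of the oriented loops. Under $\nu_N$ the rows of signs $\eta^j$ form a Markov chain, and each has law $\Omega_N^2$. For every function $F$ of one row,
\begin{equation}\label{eq:tworows}
\EE_{\nu_N}\bigl[F(\eta^0)\overline{F(\eta^m)}\bigr]=\Bigl\langle F\Omega_N,\prod_{j=1}^m\frac{T(u_j)}{\Lambda_0(u_j)}\,F\Omega_N\Bigr\rangle .
\end{equation}
Given the signs, the arcs are chosen independently in each rhombus. By uniqueness, $\Omega_N$ is invariant under rotations of the row and under $\eta\mapsto-\eta$. So $\nu_N$ is invariant under the horizontal translation by $1$.

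\medskip
\textbf{Step 2: the plane.}
We let $N\to\infty$ along a fixed non-principal ultrafilter, the same for all $W$, and call $\nu$ the limit. The law $\varpi$ of a row under $\nu$ does not depend on $W$. The law of the open edges satisfies the assumptions of Lemma~\ref{lem:phase}, and is symmetric under duality. Hence $\mathcal D$ and $\mathcal D^*$ have the same positive probability, and the conditional laws are $\phi^0$ and $\phi^1$. By (R2), these two events are almost surely disjoint.

We claim that they have probability $\frac12$. Let $S$ be the vertical shift by one period, and $A_1,A_2,A_3$ bounded local functions. By the Markov property, $\EE_{\nu_N}[A_a\cdot A_b\circ S^n]$ is a matrix element of a product of the $T(u_j)/\Lambda_0(u_j)$ over $n-O(1)$ periods, between bounded vectors which do not depend on $n$. The period is even. So, by Proposition~\ref{prop:spectrum}, this product differs from a projection of rank two, independent of $n$, by $O(e^{-cn})+o_{N\to\infty}(1)$.

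The matrix $\lim_n\EE_\nu[A_a\cdot A_b\circ S^n]$ therefore has rank at most two. By the ergodic theorem, it is the Gram matrix of the conditional expectations of the $A_a$ given the $S$-invariant events. Thus there cannot be three disjoint invariant events of positive probability, and the claim follows.

\medskip
\textbf{Step 3: the observable.}
On $\mathcal D\cup\mathcal D^*$ all loops are finite, and by (R2) each vertex is surrounded by finitely many of them. Normalize the height so that $h(z)$ is the sum of the orientations $\sigma=\pm1$ of the loops around $z$. Given the loops, these signs are independent, and equal to $\pm1$ with probability $e^{\pm\lambda}/\sqrt q$. Hence
\[
\EE[e^{-2\lambda\sigma}]=1,\qquad\EE[e^{-\lambda\sigma}i^{\sigma}]=0 .
\]
Let $f(h)=e^{-\lambda h}i^h$. Two primal vertices are connected if and only if no loop separates them. Therefore
\begin{equation}\label{eq:electric}
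\EE_\nu\bigl[f(h(x))\overline{f(h(y))}\bigm|\mathcal D\bigr]=\phi^0_{\Ls_W}(x\conn y).
\end{equation}

Given $\mathcal D$, and also given $\mathcal D^*$, the height field is horizontally mixing and $e^{-2\lambda h}$ has mean $1$. By the ergodic theorem, almost surely,
\[
e^{2\lambda h(0,j)}=\lim_{n\to\infty}\frac1n\sum_{\ell=1}^ne^{-2\lambda(h(\ell,j)-h(0,j))}.
\]
So for even $j$, the height $h(0,j)$ is a function of the row $\eta^j$, and this function depends neither on $j$ nor on $W$. This height is odd on $\mathcal D$ and even on $\mathcal D^*$. Define $F(\eta^j)=\sqrt2\,f(h(0,j))$ if $h(0,j)$ is odd, and $F(\eta^j)=0$ otherwise. Then $F$ is a unit vector of $L^2(\varpi)$, and \eqref{eq:electric} reads
\[
\phi^0_{\Ls_W}(x\conn y)=\EE_\nu\bigl[F(\eta^0)\overline{F(\eta^m)}\bigr].
\]

\textbf{Step 4: the spectral measure.}
Suppose first that $F$ is replaced by a local function. Expanding \eqref{eq:tworows} in the common eigenbasis writes it as the integral of $\prod_j\Lambda(u_j)/\Lambda_0(u_j)$ against a positive measure on the eigenvalues, independent of $W$. By Proposition~\ref{prop:spectrum}, the limit of these measures is carried by $\mathcal S$. Now approximate $F$ in $L^2(\varpi)$ by local functions. By compactness of $\mathcal S$, we obtain a probability measure $\mu$ on $\mathcal S$, independent of $W$ and $m$, such that
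\[
\phi^0_{\Ls_W}(x\conn y)=\int_{\mathcal S}\prod_{j=1}^mB(u_j)\ \mu(dB).
\]
The function $B=0$ contributes nothing. The functions $B=\pm1$ have no mass, because the left-hand side tends to $0$ as $m\to\infty$ by (R2).

For the other functions, write $z_l=\frac{\lambda}{2K}(K+it_l)$, so that
\[
s(u_j-z_l)=-\sqrt{k'}\,\jsc\Bigl(\frac{K+it_l-\alpha_j}{2}\Bigr).
\]
As $m$ and $n$ are even, $\prod_jB(u_j)=\prod_l\expo_{(x,y)}(K+it_l)$. We take for $\mu_n$ the distribution of $(t_1,\dots,t_n)$, in random order, under the part of $\mu$ with $n$ zeros.
\end{proof}

\section{Two-point function on isoradial graphs}\label{sec:local}

We first show that the possible surroundings of a lens form a directed family. We then compute the supremum over this family, and prove that every infinite graph attains it. Moving train-tracks by flips is a method of \cite{Bax78}, developed for percolation models in \cite{GM,DLM}.

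\subsection{Changing the surroundings of a lens}

For a lens $\Ps$, a \emph{$\Ps$-event} is an event determined by the edges of $\Ps$ and by the connections between the primal vertices of $\Ps$.

\begin{lem}\label{lem:amalgam}
Let $\Qs_1$ and $\Qs_2$ be tiled polygons containing the same lens $\Ps$. There is a tiled polygon $\Qs\supset\Qs_2$ such that $\phi^0_\Qs(A)\ge\phi^0_{\Qs_1}(A)$ for every increasing $\Ps$-event $A$.
\end{lem}

\begin{proof}
After a small change of the upward direction, $\Ps$, $\Qs_1$ and $\Qs_2$ are all lenses. Let $\gamma_L$ and $\gamma_R$ be the left and right sides of $\Ps$. In $\Qs_i$, choose monotone paths $a_i$ from the bottom of $\Qs_i$ to that of $\Ps$, and $b_i$ from the top of $\Ps$ to that of $\Qs_i$.

Attach a translate of $a_2$ below $\Qs_1$ and a translate of $b_2$ above it, and complete this lens into a tiled polygon $\Qs_1'$. Define $\Qs_2'$ symmetrically. Then $\Qs_1'$ and $\Qs_2'$ tile the same polygon. In each of them, $\Ps$ is joined to the bottom and to the top by monotone paths $a$ and $b$, whose steps are the same in both, up to order. Let $\hat a$ and $\hat b$ be their rightmost rearrangements.

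The region to the right of the path $a\gamma_Rb$ has a tiling containing $\hat a\gamma_R\hat b$. By (G1), flips inside this region transform $\Qs_i'$ into a tiling containing $\hat a$, $\Ps$ and $\hat b$. By (G1) again, the two resulting tilings are related by flips to the left of $\hat a\gamma_L\hat b$ and to the right of $\hat a\gamma_R\hat b$. None of these flips removes a vertex or a rhombus of $\Ps$. By (R1), $\phi^0_{\Qs_2'}(A)=\phi^0_{\Qs_1'}(A)\ge\phi^0_{\Qs_1}(A)$.
\end{proof}

\subsection{The maximal two-point function}

Let $\gamma$ be a monotone path between primal vertices $x\ne y$, with parameters $\alpha_1,\dots,\alpha_m$. Set
\[
g(\gamma)=\sup_{\Qs\supset\gamma}\phi^0_\Qs(x\conn y),\qquad
I(v)=\sum_nI_n(v),\qquad I_n(v)=\int\prod_{l=1}^n\expo_{(x,y)}(v+it_l)\,\mu_n(dt).
\]
Call a real number $v$ \emph{admissible} if $|v-\alpha_j|<K$ for all $j$. Admissible numbers form a non-empty open interval. In the vertical strip over this interval, $|\expo_{(x,y)}|\le1$, so $I$ is holomorphic there.

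\begin{prop}\label{prop:sup}
For every admissible $v$, we have $g(\gamma)=I(v)$.
\end{prop}

\begin{proof}
Rotate the plane so that the direction $\frac{\pi}{2K}v$ is vertical. By Proposition~\ref{prop:layered}, $I(v)=\phi^0_{\Ls_W}(x\conn y)$ for every layered graph having $\gamma$ in its column $\ell=0$. Since $\Ls_W$ is exhausted by the lenses $B_n=[-n,n]^2$, we get $I(v)\le g(\gamma)$.

Conversely, fix a tiled polygon $\Qs_0\supset\gamma$, and let $p=\phi^0_{\Qs_0}(x\conn y)$. We must prove that $I(v)\ge p$. By continuity of $I$, we may assume that no side of $\Qs_0$ is horizontal. Extend $\gamma$ to a monotone path from the bottom to the top of $\Qs_0$, and add one upward step if its length is odd. Let $W$ be the periodic repetition of its steps.

\medskip
\textbf{A maximal measure on $\Ls_W$.}
By Lemma~\ref{lem:amalgam}, the restrictions to $B_n$ of the measures $\phi^0_\Qs$, $\Qs\supset B_n$, form a directed family for stochastic order. It has a supremum, which is a limit of its members. By the same lemma, these suprema are consistent as $n$ varies. They define a measure $\psi$ on $\Ls_W$. It is periodic by construction. It inherits positive association, finite energy and the Markov property.

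The same construction for the dual graph gives a translate $\psi^*$ of $\psi$. Under $\phi^0_\Qs$ the dual configuration is wired, so it dominates the free measure on the dual graph of $\Qs$. By Lemma~\ref{lem:amalgam}, one polygon $\Qs$ can be used to approach both suprema. So the dual configuration under $\psi$ dominates $\psi^*$, and $\psi(\mathcal D^*)\le\psi(\mathcal D)$. Lemma~\ref{lem:phase} now gives
\begin{equation}\label{eq:component}
\psi(\mathcal D)>0,\qquad\psi(\,\cdot\,|\,\mathcal D)=\phi^0_{\Ls_W}.
\end{equation}

\textbf{Comparison with independent copies of $\Qs_0$.}
Let $(x_j,y_j)$, $1\le j\le J$, be successive translates of $(x,y)$ by the period of $W$. The corresponding translates of $\Qs_0$, stacked along the column $\ell=0$, form a lens. Its free measure is a product. So in any completion of this lens, the number of $j$ with $x_j\conn y_j$ dominates a binomial variable with parameters $J$ and $p$.

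Apply Lemma~\ref{lem:amalgam} to this completion, taking for $\Ps$ the corresponding part of the column. Every tiled polygon containing a large $B_n$ has an extension in which the same domination holds. Free measures increase under extension, so $\psi$ is a limit of measures with this property.

Let $p'<p$. Let $A_J$ be the event that the clusters of $x_1,\dots,x_J$ are finite, and that $x_j\conn y_j$ for at most $p'J$ indices. It is an increasing union of local events. Hence $\psi(A_J)$ is at most the probability that the binomial variable does not exceed $p'J$, which tends to $0$. By \eqref{eq:component}, $\phi^0_{\Ls_W}(A_J)\to0$ as well. Under $\phi^0_{\Ls_W}$ all clusters are finite, and by the ergodic theorem the proportion of indices with $x_j\conn y_j$ tends to $I(v)$. Therefore $I(v)\ge p'$.
\end{proof}

Proposition~\ref{prop:sup} expresses an exact invariance under rotations. We now transfer it to the spectral measures. A related use of rotational invariance, for scaling limits of the delocalized six-vertex model, is made in \cite{DKLM}.

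The function $I$ is constant on a real interval, hence on the whole strip. So $I$ is unchanged, for every $\gamma$, when each $\mu_n$ is averaged over the diagonal translations $(t_l)\mapsto(t_l+t)$. \emph{From now on, $\mu_n$ denotes this averaged measure.}

Each $I_n$ is holomorphic in the larger strip where $|\Re v-\alpha_j|<2K$ for all $j$, since $\expo_{(x,y)}$ has no pole there. It is now invariant under imaginary translations, so it is constant. This strip contains $v_{x,y}$, as well as the point $v_0+2iK'$ of Lemma~\ref{lem:saddle}. Consequently,
\begin{equation}\label{eq:g}
g(\gamma)=\sum_nI_n(v_{x,y})=\sum_nI_n(v_0+2iK')\le e^{-2\tau(x,y)} .
\end{equation}

\subsection{Local formula}

Theorem~\ref{thm:local} follows from \eqref{eq:g} and the next result, applied to a minimal path from $x$ to $y$.

\begin{thm}\label{thm:lens}
Let $\Ps$ be a lens contained in $\Gs^\diamond$, and $A$ an increasing $\Ps$-event. Then
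\[
\phi^0_\Gs(A)=\sup_{\Qs\supset\Ps}\phi^0_\Qs(A).
\]
In particular, probabilities of $\Ps$-events do not depend on the graph outside $\Ps$.
\end{thm}

\begin{proof}
The inequality $\le$ follows from (G2) and monotonicity. For the converse, fix $\Qs_1\supset\Ps$. Let $U$ be the set of vertices of $\Gs$ in a ball of large radius $n$ around $\Ps$, and $\partial U$ the set of its outer neighbors. By (G2), there is a tiled polygon $\Qs_2$ containing all rhombi of $\Gs^\diamond$ which touch $U$, and a minimal path from each vertex of $\Ps$ to each vertex of $\partial U$. Let $\Qs\supset\Qs_2$ be given by Lemma~\ref{lem:amalgam}.

By Section~\ref{sec:geom} and Lemma~\ref{lem:saddle}, $\tau(x,z)\ge c|x-z|$ for all vertices $x,z$ of $\Gs$. The bound \eqref{eq:g} holds in every tiled polygon, so
\[
\phi^0_\Qs(\Ps\conn\partial U)\le C(\Ps)\,n^2e^{-cn}.
\]
If $\Ps$ is not connected to $\partial U$, condition on the clusters of $\partial U$. What remains of $U$ carries the free measure of a finite subgraph of $\Gs$. Hence
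\[
\phi^0_{\Qs_1}(A)\le\phi^0_\Qs(A)\le\phi^0_\Gs(A)+C(\Ps)\,n^2e^{-cn},
\]
and we let $n\to\infty$.
\end{proof}

\subsection{Asymptotics of the two-point function}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
The bound on $\tau$ and the upper bound have just been proved. We turn to the lower bound. Constants below depend only on $q$ and $\varepsilon$. Consider a minimal path with $m$ steps, and let $E(w)=\expo_{(x,y)}(v_0+2iK'+w)$.

Write $(t_1,t_2)=(t+\theta,t-\theta)$ with $|\theta|\le K'$, and let $\bar\mu$ be the distribution of $\theta$ under $\mu_2$. Since $\mu_2$ is invariant under diagonal translations, \eqref{eq:g} and Lemma~\ref{lem:saddle} give
\begin{equation}\label{eq:two}
\phi^0_\Gs(x\conn y)=\int J(\theta)\,\bar\mu(d\theta)+O(e^{-4\tau}),
\end{equation}
where
\[
J(\theta)=\frac1{4K'}\int_{-2K'}^{2K'}E(it+i\theta)E(it-i\theta)\,dt .
\]
The function $J$ is real, because $E(\bar w)=\overline{E(w)}$. One of the numbers $t\pm\theta$ is at distance at least $|\theta|$ from $4K'\ZZ$, so
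\begin{equation}\label{eq:Jupper}
|J(\theta)|\le e^{-2\tau-cm\theta^2}.
\end{equation}

\textbf{The support of $\bar\mu$ contains $0$.}
On $\ZZ^2$, positive association and the symmetry in the diagonal give $\phi^0(0\conn(n,n))\ge\phi^0(0\conn z)^2$ for every $z$ at graph distance $n$ from $0$. By (R4), $\phi^0(0\conn(n,n))\ge k'^{\,2n+o(n)}$. A minimal path from $0$ to $(n,n)$ has $2n$ equal steps, so $e^{-2\tau}=k'^{\,2n}$. In view of \eqref{eq:two} and \eqref{eq:Jupper}, this forces $\bar\mu([-\delta,\delta])>0$ for every $\delta>0$.

\medskip
\textbf{Saddle-point analysis for small $\theta$.}
Write $E=e^{-m\zeta}$, where $\zeta(w)=\frac1m\sum_j\chi(v_0+w-\alpha_j)$. This function is real on $\RR$, and is holomorphic and uniformly bounded for $|\Im w|\le K'$. We have $m\zeta(0)=\tau$ and $\zeta'(0)=0$. By Lemma~\ref{lem:saddle}, $\zeta''(0)\le-2c$.

The function $\zeta_\theta(w)=\zeta(w+i\theta)+\zeta(w-i\theta)$ is also real on $\RR$. For small $\theta$ it thus has a real critical point $w_\theta=O(\theta^2)$, with
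\[
m\zeta_\theta(w_\theta)=2\tau+O(m\theta^2),\qquad\zeta_\theta''(w_\theta)\le-c .
\]
Fix $t_0>0$ small, then $\theta_0>0$ much smaller than $t_0$, and let $|\theta|\le\theta_0$. In the integral defining $J$, replace the segment $[-it_0,it_0]$ by its translate by $w_\theta$, together with two short horizontal segments. Outside the translated segment, the integrand is at most $e^{-2\tau-cmt_0^2/2}$ in modulus, by Lemma~\ref{lem:saddle} and the bound on $\zeta'$. On the translated segment,
\[
\zeta_\theta(w_\theta+it)=\zeta_\theta(w_\theta)+\tfrac12|\zeta_\theta''(w_\theta)|t^2+O(|t|^3),
\]
so Laplace's method applies uniformly. For large $m$ we obtain
\[
J(\theta)\ge c\,m^{-1/2}e^{-2\tau-Cm\theta^2}>0\qquad\text{for }|\theta|\le\theta_0 .
\]

We now use the positivity of $\bar\mu$. With \eqref{eq:two} and \eqref{eq:Jupper}, it gives, for $0<\delta<\theta_0$,
\[
e^{2\tau}\phi^0_\Gs(x\conn y)\ge c\,m^{-1/2}\,\bar\mu([-\delta,\delta])\,e^{-Cm\delta^2}-e^{-cm\theta_0^2}-e^{-2\tau}.
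\]
Let $m\to\infty$ and then $\delta\to0$. Since $\tau\ge cm$ and $m$ is comparable to $|x-y|$, the lower bound follows.

\medskip
\textbf{Conclusion.}
With a single factor $E$, the same use of Laplace's method gives
\begin{equation}\label{eq:green}
G^{m(k)}(x,y)=\frac{k'\,e^{-\tau}}{2\sqrt{2\pi m|\zeta''(0)|}}\,(1+o(1)).
\end{equation}
This proves the comparison with the Green function.

The upper bound excludes infinite clusters under $\phi^0_\Gs$. Under $\phi^1_\Gs$, the dual configuration is the free measure of the dual graph, to which the upper bound also applies. A dual circuit around the ball of radius $n$ contains vertices $z,z'$ with $|z'|\le|z|$ and $|z-z'|\ge|z|\ge n$. By a union bound, the probability that such a circuit is open tends to $0$. So there is almost surely an infinite primal cluster.
\end{proof}

\begin{rem}
Formula \eqref{eq:green} is proved in \cite[Section 4.3]{BdTR} for quasicrystalline graphs, and conjectured there in general. The missing uniform lower bound on $|\zeta''(0)|$ is provided by Lemma~\ref{lem:saddle}.
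\end{rem}

\section{The periodic case}\label{sec:periodic}

Let $\Gs$ be $\ZZ^2$-periodic, and set $z(u)=\expo_{(x,x+(1,0))}(u)$ and $w(u)=\expo_{(x,x+(0,1))}(u)$. We recall from \cite[Section 5.3]{BdTR} that $(z,w)$ parametrizes the spectral curve of the massive Laplacian. The set $D$ is convex and centrally symmetric, and its boundary is the image of $\RR+2iK'$ under $(\log|z|,\log|w|)$.

\begin{proof}[Proof of Theorem~\ref{thm:wulff}]
For $\mathbf r=(r_1,r_2)$ we have $\expo_{(x,x+\mathbf r)}=z^{r_1}w^{r_2}$. Hence
\[
\tau(x,x+\mathbf r)=\max_{p\in\partial D}(-p\cdot\mathbf r)=\max_{p\in\overline D}\,p\cdot\mathbf r .
\]
By Theorem~\ref{thm:decay}, $\xi^{-1}$ is the support function of $2\overline D$. Thus $\mathcal W=2\overline D$.

On $\ZZ^2$, the massive Laplacian has conductances $1/\sqrt{k'}$ and squared mass $2(1-1/\sqrt{k'})^2$, see \cite[Section 3.1]{BdTR}. Its spectral curve is therefore
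\[
z+z^{-1}+w+w^{-1}=2\bigl(\sqrt{k'}+1/\sqrt{k'}\bigr).
\]
The boundary of $D$ corresponds to $z,w>0$, which gives the stated equation.
\end{proof}

\begin{rem}
As $q$ ranges over $(4,\infty)$, the modulus $k$ ranges over $(0,1)$. By \cite[Section 5.3.2]{BdTR}, massive Laplacians realize all Harnack curves of genus $1$ which are invariant under $(z,w)\mapsto(z^{-1},w^{-1})$. So, up to the factor $2$, the holes of the amoebas of these curves are exactly the Wulff crystals of the periodic $Z$-invariant random-cluster models with $q>4$.
\end{rem}

\end{document}
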